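\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\co}{\operatorname{co}}
\newcommand{\osc}{\operatorname{osc}}

\title{\textbf{The Exact Class of Hamiltonians for\\
Hamilton--Jacobi Equations Driven by Brownian Motion}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the continuous Hamiltonians $H$ for which the equation
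$du=H(Du)\circ dB$, driven by a Brownian motion, is well posed, in the sense that
the solutions driven by regularisations of $B$ converge. For arbitrary continuous
signals, Lions and Souganidis showed that the answer is the class of differences of
convex functions. For Brownian signals, the known sufficient conditions did not
reach Hamiltonians with a single derivative. We prove that the equation is well
posed if and only if $H$ is a limit of smooth functions for an explicit family of
seminorms. Every $C^1$ Hamiltonian qualifies, in any dimension. In dimension one,
the exact class is $W^{1,2}_{\rm loc}$. Lipschitz continuity is sufficient in
dimension one and in no other dimension. The proof builds on an idea of Delarue and
Hammersley: the reflection that keeps a random function monotone drops out of
It\^o's formula when the test function depends only on its law.
\end{abstract}

\section{Introduction}

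\subsection{Stochastic Hamilton--Jacobi equations}

Let $H:\R^d\to\R^m$ be continuous and let $B$ be a standard $m$-dimensional
Brownian motion. We study the equation
\begin{equation}
\label{eq:HJ}
du=\sum_{i=1}^m H^i(Du)\circ dB^i \quad\text{in } (0,1]\times\R^d,
\qquad u(0,\cdot)=u_0,
\end{equation}
where $u_0$ is uniformly continuous. Other time horizons follow by scaling.

Call a path $\zeta:[0,1]\to\R^m$ \emph{regular} if it is continuous and piecewise
$C^1$. For such a path, the problem
\begin{equation}
\label{eq:HJzeta}
\partial_t u=H(Du)\cdot\dot\zeta(t),\qquad u(0,\cdot)=u_0,
\end{equation}
has a unique uniformly continuous viscosity solution, denoted $u^{H,\zeta}$.
Solving \eqref{eq:HJ} means showing that $u^{H,\zeta}$ has a limit as $\zeta$
approaches $B$. We allow all the regularisations obtained by averaging time changes.
A sequence $(\zeta_k)_{k\ge1}$ of regular paths is \emph{admissible} if
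\[
\zeta_k(t)=\int B\bigl(\tau_k(\theta,t)\bigr)\,\nu_k(d\theta),\qquad t\in[0,1],
\]
where
\smallskip

\noindent\textbf{A.1} $\tau_k(\theta,\cdot)$ is a non-decreasing map from $[0,1]$
into itself, measurable in $\theta$, and
$\delta_k:=\sup_{\theta,t}|\tau_k(\theta,t)-t|$ tends to $0$;
\smallskip

\noindent\textbf{A.2} $\nu_k$ is a signed measure of mass one, and the total
variations $|\nu_k|$ are bounded.
\smallskip

This is a pathwise notion: $\tau_k$ and $\nu_k$ may depend on the whole trajectory
of $B$. Piecewise linear interpolations along partitions $(t_n)$ with vanishing mesh
are admissible. To see this, take $\theta$ uniform on $(0,1)$ and send
$t\in[t_n,t_{n+1}]$ to $t_{n+1}$ if $t-t_n>\theta(t_{n+1}-t_n)$, and to $t_n$
otherwise. We write $B^k$ for the interpolation with step $2^{-k}$. Convolutions of
$B$ (extended by constants) with a rescaled $C^1_c$ kernel of integral one are also
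admissible, and so are fixed affine combinations of admissible sequences.

We say that \eqref{eq:HJ} is \emph{well posed} if, with probability one, for every
uniformly continuous $u_0$ and every admissible sequence, $u^{H,\zeta_k}$ converges
uniformly on $[0,1]\times\R^d$. Since two admissible sequences can be interlaced,
the limit $u^H$ does not depend on the sequence. It inherits the comparison
principle from \eqref{eq:HJzeta}. The problem is to find the Hamiltonians for which
\eqref{eq:HJ} is well posed.

\subsection{Main results}

Let $K_L$ be the closed ball of $\R^d$ with centre $0$ and radius $L>0$. Given a
continuous $G:\R^d\to\R^m$, consider the vector fields $V:K_L\to\R^d$ such that
\begin{equation}
\label{eq:V}
|G(p)-G(q)|^2\le\bigl(V(p)-V(q)\bigr)\cdot(p-q),\qquad p,q\in K_L,
\end{equation}
and set, with $\inf\emptyset=\infty$,
\[
[G]_L^2:=\inf\Bigl\{\sup_{K_L}|V| \;:\; V\text{ satisfies \eqref{eq:V}}\Bigr\},
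\qquad \|G\|_L:=\sup_{K_L}|G|+[G]_L .
\]
Young's inequality shows that $\|\cdot\|_L$ is a seminorm. We denote by $\cH$ the
space of continuous $H$ such that $\|H\|_L<\infty$ for all $L$. We denote by $\cH_0$
the subspace of those $H$ such that $\inf_{G\in C^2}\|H-G\|_L=0$ for all $L$.

\begin{theorem}
\label{thm:main}
Equation \eqref{eq:HJ} is well posed if and only if $H\in\cH_0$. Moreover, for
$H,\widetilde H\in\cH_0$ and an $L$-Lipschitz initial condition,
\begin{equation}
\label{eq:stability}
\E\bigl[\|u^H-u^{\widetilde H}\|_\infty\bigr]\le C_{d,m,L}\,\|H-\widetilde H\|_L .
\end{equation}
\end{theorem}

The larger space $\cH$ marks the boundary between compactness and instantaneous
blow-up.

\begin{theorem}
\label{thm:dichotomy}
(i) Let $H\in\cH$. With probability one, for every uniformly continuous $u_0$ and
every admissible sequence, the functions $u^{H,\zeta_k}$ are uniformly
equicontinuous on $[0,1]\times\R^d$.

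(ii) Let $\|H\|_L=\infty$ for some $L$, and let $u_0(x)=(L+3)|x|$. With probability
one, for every sequence of regular paths $\zeta_k$ converging uniformly to $B$,
admissible or not,
\[
\lim_{k\to\infty}u^{H,\zeta_k}(t,x)=+\infty,\qquad t\in(0,1],\ x\in\R^d .
\]
\end{theorem}

For the usual function spaces, this gives the following answers.

\begin{corollary}
\label{cor}
(i) In every dimension, \eqref{eq:HJ} is well posed for every $H\in C^1$.

(ii) If $d=1$, then \eqref{eq:HJ} is well posed if and only if
$H\in W^{1,2}_{\rm loc}(\R)$. If $d$ is arbitrary and $H(p)=h(|p|)$, it is well posed
if and only if $h\in W^{1,2}_{\rm loc}([0,\infty))$. In both cases, blow-up occurs
when the condition fails. Thus $H(p)=|p|^\beta$ is allowed exactly when $\beta>1/2$.

(iii) Locally Lipschitz Hamiltonians belong to $\cH$. However, for every $d\ge2$,
there is a Lipschitz $H:\R^d\to\R$ for which \eqref{eq:HJ} is not well posed. If
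$d\ge3$, one can choose $H$ and a Lipschitz $u_0$ such that, almost surely,
\begin{equation}
\label{eq:oscillation}
\liminf_{k\to\infty}u^{H,B^k}(1,0)<0<\limsup_{k\to\infty}u^{H,B^k}(1,0).
\end{equation}
\end{corollary}

Condition \eqref{eq:V} has a simple meaning. The formal It\^o correction in
\eqref{eq:HJ} is $\frac12\sum_i DH^i(Du)\cdot D^2u\,DH^i(Du)$. When $u$ is convex,
\eqref{eq:V} bounds it by the divergence $\frac12\operatorname{div}V(Du)$, whose
spatial averages require no estimate on $D^2u$.

\subsection{Connection with earlier work and prospects}

The theory of \eqref{eq:HJ} was created by Lions and Souganidis \cite{LS1,LS2}; see
\cite{Souganidis} for an account. They proved that $\zeta\mapsto u^{H,\zeta}$ extends
continuously to all continuous paths, for all initial conditions, if and only if the
components of $H$ are differences of convex functions. This is a condition on two
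derivatives of $H$, and less should be needed for Brownian paths. Lions, Seeger and
Souganidis \cite{LSS} studied the trade-off between the regularity of $H$ and that of
the path by real interpolation. For Brownian paths, their results cover
$H\in C^{1,\alpha}$ with $\alpha>0$ and, more generally, an interpolation space
halfway between continuous functions and differences of convex functions. They also
used the example $|p|^\beta$ to show that approximations can blow up when
$\beta<1/2$. The endpoint question, whether $C^1$ or Lipschitz regularity is enough
for Brownian motion, is left open by \cite{Souganidis,LSS}. To our knowledge it has
remained open, even for $d=1$, and no necessary and sufficient condition was known.
Corollary~\ref{cor} answers this question, and Theorem~\ref{thm:main} is the
Brownian counterpart of the characterisation in \cite{LS2}.

Several of our ingredients are borrowed. The reduction to a conical initial
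condition and the iteration of Hopf's formula belong to the Lions--Souganidis theory
\cite{LS2,Souganidis,LSS}; we reprove what we need in Section~\ref{se:2}. The
description of scalar conservation laws by convex envelopes, or by a reflection on
the cone of monotone functions, is due to Brenier and Grenier \cite{BG} and Brenier
\cite{Brenier}. Scalar reflected equations were used by Gassiat and Gess \cite{GG}
to bound second derivatives of solutions, and infinite speed of propagation, which
lies behind our counterexample, was exhibited by Gassiat \cite{Gassiat}. The
smoothing of a maximum in Lemma~\ref{lem:onestep} is familiar from Gaussian
comparison inequalities \cite{Chatterjee}. The space $\cH$ resembles the Sobolev
space introduced in complex dynamics by Dinh and Sibony \cite{DS}.

We do not treat Hamiltonians that depend on $x$. Also, when $H\in\cH\setminus\cH_0$,
a particular sequence of approximations may still converge, and we do not
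characterise when this happens.

\subsection{Strategy of proof}

The guiding idea comes from the It\^o formula of Delarue and Hammersley \cite{DHito}
for their rearranged stochastic heat equation \cite{DH}. Take $d=m=1$ and
$u_0=L|\cdot|$. The solution stays convex, so the derivative $X_t$ of its Legendre
transform is a non-decreasing function on $[-L,L]$, that is, a quantile function.
Formally,
\[
dX_t(p)=-H'(p)\,dB_t+d\eta_t(p),
\]
where the reflection $\eta$ preserves monotonicity. This is the equation of
\cite{DH} with the Laplacian removed. The insight of \cite{DHito} is that one should
expand a function of the \emph{law} of $X_t$ along a time discretisation, because
the reflection then makes no contribution. Here this suggests the identity
\begin{equation}
\label{eq:formal}
\frac{d}{dt}\,\E\int_{-L}^L\Theta\bigl(X_t(p)\bigr)\,dp
=\frac12\,\E\int_{-L}^L\Theta''\bigl(X_t(p)\bigr)\,|H'(p)|^2\,dp ,
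\end{equation}
which involves only $|H'|^2$. Being an equality, it should give both a sufficient
and a necessary condition.

We use \eqref{eq:formal} only as a guide, and prove two discrete substitutes that
hold in every dimension. First, $\int\Theta(X_t)\,dp=\int\Theta\,\partial_x^2u$ is a
linear functional of $u$. We therefore expand spatial averages of $u$, which yields
an upper bound. Second, for $\Theta(x)=x^2$, the reflection disappears because it
contributes an exact derivative in $p$. We keep this derivative instead of
integrating it out, and it supplies the field $V$ in \eqref{eq:V}.
Section~\ref{se:2} introduces the scheme, and Section~\ref{se:3} contains the two
expansions. The theorems are proved in Section~\ref{se:4} and the corollary in
Section~\ref{se:5}.

We write $\osc_I\zeta$ for the diameter of $\zeta(I)$. For $\varepsilon\in(0,1)$,
$\varrho_\varepsilon$ is a smooth probability density supported in $K_\varepsilon$.

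\section{Approximation scheme}
\label{se:2}

\subsection{Convex envelope}

Let $K$ be a closed ball. For a bounded function $f$ on $K$, let $\co f$ be the
supremum of its affine minorants. Given $f_1,\dots,f_N\in C(K)$, define
\begin{equation}
\label{eq:scheme}
\psi_0=0,\qquad \psi_n=\co(\psi_{n-1}-f_n),\qquad
J(f_1,\dots,f_N):=-\inf_K\psi_N .
\end{equation}
The Legendre transform does not distinguish a function from its convex envelope, so
\begin{equation}
\label{eq:phi}
\phi_n(x):=\sup_{p\in K}\bigl\{p\cdot x-\psi_n(p)\bigr\}
=\sup_{p\in K}\bigl\{p\cdot x+f_n(p)-\psi_{n-1}(p)\bigr\},\qquad J=\phi_N(0).
\end{equation}

\begin{lemma}
\label{lem:J}
The functional $J$ is sublinear, and
$|J(f)-J(\widetilde f)|\le\sum_n\sup_K|f_n-\widetilde f_n|$. It is unchanged by the
insertion of a zero entry. It does not decrease when an entry $f+g$ is replaced by
two consecutive entries $f,g$, or when the ball is enlarged.
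\end{lemma}

\begin{proof}
The operation $\co$ is monotone, idempotent, superadditive, positively homogeneous
and non-expansive for the supremum norm. The first three claims follow by induction
on $n$. The fourth follows from $\co(\co(\psi-f)-g)\le\co(\psi-f-g)$. Finally, an
affine minorant on a ball is an affine minorant on any smaller ball. By induction,
the functions $\psi_n$ built on the larger ball lie below those built on the smaller
one.
\end{proof}

\subsection{Scheme}

Let $G$ be a continuous Hamiltonian and $\zeta$ a continuous path. For a finite
sequence of times $\pi=(t_0\le\dots\le t_N)$, we run \eqref{eq:scheme} on $K_L$ with
\[
f_n=G\cdot\xi_n,\qquad \xi_n:=\zeta(t_n)-\zeta(t_{n-1}),
\]
and we denote the resulting value of $J$ by $J^L_\pi(G,\zeta)$. For an interval
$I=[s,t]\subset[0,1]$, let
\begin{align*}
J^L_I(G,\zeta)&:=\sup\bigl\{J^L_\pi(G,\zeta):\ t_0=s,\ t_N=t\bigr\},\\
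\Lambda^L_I(G,\zeta)&:=\sup\bigl\{J^L_\pi(\pm G,\zeta):\ s\le t_0,\ t_N\le t\bigr\}.
\end{align*}
The index $I$ is omitted when $I=[0,1]$. These quantities may equal $+\infty$. By
Lemma~\ref{lem:J}, $J^L_I$ is sublinear and $\Lambda^L_I$ is a seminorm in each of
the two arguments. Both are non-decreasing in $L$ and lower semicontinuous in $\zeta$
for the uniform topology. For absolutely continuous paths,
\begin{equation}
\label{eq:BV}
\Lambda^L(G,\zeta)\le\sup_{K_L}|G|\int_0^1|\dot\zeta(t)|\,dt .
\end{equation}

\begin{lemma}
\label{lem:Lambda}
The following properties hold.
\begin{enumerate}
\item[(i)] If $\pi_k$ are partitions of $I$ with vanishing mesh, then
$J^L_{\pi_k}(G,\zeta)\to J^L_I(G,\zeta)$.
\item[(ii)] $\Lambda^L_I(G,\zeta)\le J^L_I(G,\zeta)+J^L_I(-G,\zeta)
+3\sup_{K_L}|G|\,\osc_I\zeta$.
\item[(iii)] For an admissible sequence,
$\Lambda^L_I(G,\zeta_k)\le|\nu_k|\,\Lambda^L_{I_k}(G,B)$, where $I_k$ is the closed
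$\delta_k$-neighbourhood of $I$ in $[0,1]$.
\item[(iv)] $\Lambda^L(G*\varrho_\varepsilon,\zeta)\le\Lambda^{L+1}(G,\zeta)$.
\item[(v)] If $G\in C^2$, then $\Lambda^L(G,\zeta)\le C_{G,L}\osc_{[0,1]}\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix a partition $\pi$ of $I$. Move each of its points to the last point of
$\pi_k$ that does not exceed it, and call the result $\pi_k'$. By Lemma~\ref{lem:J},
$J^L_{\pi_k}\ge J^L_{\pi'_k}\to J^L_\pi$. Take the supremum over $\pi$.

(ii) Put $a=\sup_{K_L}|G|\osc_I\zeta$. Adding the two endpoints of $I$ to a sequence
changes $J^L_\pi$ by at most $2a$. Hence
$\Lambda^L_I(G,\zeta)\le\max_\pm J^L_I(\pm G,\zeta)+2a$. Both $J^L_I(\pm G,\zeta)$ are
at least $-a$, which gives the claim.

(iii) For fixed $\pi$, $\max_\pm J^L_\pi(\pm G,\cdot)$ is a seminorm of the finitely
many increments. The increments of $\zeta_k$ along $\pi$ are the $\nu_k$-integrals of
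those of $B$ along the non-decreasing sequences $\tau_k(\theta,\pi)\subset I_k$. The
triangle inequality concludes.

(iv) For $|q|\le1$, the scheme for $G(\cdot-q)$ on $K_L$ is a translate of the scheme
for $G$ on $K_L-q\subset K_{L+1}$. So
$J^L_\pi(\pm G(\cdot-q),\zeta)\le\Lambda^{L+1}(G,\zeta)$. Average over $q$, using that
$J$ is convex and continuous.

(v) Let $\delta=\osc_{[0,1]}\zeta$. For $\kappa$ large enough, depending only on $G$
and $L$, the functions
\[
\chi_n(p)=\kappa\delta\,(|p|^2-L^2)-G(p)\cdot\bigl(\zeta(t_n)-\zeta(t_0)\bigr)
\]
are convex on $K_L$. They satisfy $\chi_0\le0$ and $\chi_n=\chi_{n-1}-f_n$. By
induction $\chi_n\le\psi_n$, whence $J^L_\pi\le(\kappa L^2+\sup_{K_L}|G|)\delta$. The
same holds for $-G$.
\end{proof}

We now connect the scheme with \eqref{eq:HJzeta}. We use two classical facts on the
equation $\partial_tu=F(t,Du)$ in the whole space, with $F$ continuous. They are
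applied successively on the intervals where $\zeta$ is $C^1$.
\smallskip

\noindent\textbf{V.1} (\cite{CL,CIL}) A uniformly continuous subsolution that starts
below a uniformly continuous supersolution stays below it. Consequently, the solution
map is non-expansive for the supremum norm and preserves spatial Lipschitz constants.
Two solutions with the same $L$-Lipschitz initial condition and Hamiltonians
$F,\widetilde F$ differ by at most $\int\sup_{K_L}|F-\widetilde F|\,dt$.
\smallskip

\noindent\textbf{V.2} (Hopf's formula, \cite{BE}) If $F$ does not depend on $t$ and
$u_0$ is convex and Lipschitz, with Legendre transform $\psi$, then
$u(t,x)=\sup_p\{p\cdot x+tF(p)-\psi(p)\}$.

\begin{lemma}
\label{lem:doubling}
Let $\zeta,\widetilde\zeta$ be regular paths. If $u_0=L|\cdot|$, then
\begin{equation}
\label{eq:cone}
u^{H,\zeta}(t,0)=J^L_{[0,t]}(H,\zeta).
\end{equation}
If $u_0$ is any $L$-Lipschitz function, then
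\begin{align}
\|u^{H,\zeta}-u^{\widetilde H,\zeta}\|_\infty&\le\Lambda^L(H-\widetilde H,\zeta),
\label{eq:dH}\\
\|u^{H,\zeta}-u^{H,\widetilde\zeta}\|_\infty&\le\Lambda^L(H,\zeta-\widetilde\zeta),
\label{eq:dzeta}\\
\|u^{H,\zeta}(t,\cdot)-u^{H,\zeta}(s,\cdot)\|_\infty&\le\Lambda^L_{[s,t]}(H,\zeta).
\label{eq:dt}
\end{align}
\end{lemma}

\begin{proof}
Let $\zeta^\pi$ interpolate $\zeta$ linearly along a partition $\pi$ of $[0,t]$. By
\textbf{V.2} and \eqref{eq:phi}, the solution started from $L|\cdot|=\phi_0$ and
driven by $\zeta^\pi$ equals $\phi_n$ at time $t_n$. As the mesh vanishes,
$\dot\zeta^\pi\to\dot\zeta$ in $L^1$. So \eqref{eq:cone} follows from \textbf{V.1}
and Lemma~\ref{lem:Lambda}(i).

Next, let $u,\widetilde u$ start from $u_0$ and solve the equations with Hamiltonians
$F,\widetilde F$. By the usual doubling of variables (see \cite{CIL}),
$u(t,x)-\widetilde u(t,y)$ is a subsolution of
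\[
\partial_tw=F(t,D_xw)-\widetilde F(t,-D_yw).
\]
Let $\phi$ solve $\partial_t\phi=(F-\widetilde F)(t,D\phi)$ with
$\phi(0,\cdot)=L|\cdot|$. Every test function touching $\phi(t,x-y)$ has opposite
gradients in $x$ and $y$ at the contact point, so $\phi(t,x-y)$ solves the doubled
equation. Since $u_0(x)-u_0(y)\le L|x-y|$, \textbf{V.1} gives
$u(t,x)-\widetilde u(t,x)\le\phi(t,0)$. Together with \eqref{eq:cone}, and after
exchanging $u$ and $\widetilde u$, this proves \eqref{eq:dH} and \eqref{eq:dzeta}.
The same argument, started at time $s$ with $\widetilde F=0$, proves \eqref{eq:dt}.
\end{proof}

\section{Two expansions along the scheme}
\label{se:3}

We now take $\zeta=B$. We show that the random seminorms $\Lambda^L(\cdot,B)$ and the
deterministic seminorms $\|\cdot\|_L$ control each other.

\subsection{Upper bound}

Let $\gamma_r$ be the centred Gaussian density on $\R^d$ with covariance $r^2I_d$. It
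satisfies $\int|x|\gamma_r\,dx\le r\sqrt d$ and $\int|D\gamma_r|\,dx\le\sqrt d/r$. The
next lemma is an It\^o inequality for one step of the scheme.

\begin{lemma}
\label{lem:onestep}
Let $G$ and a bounded field $V$ satisfy \eqref{eq:V}. For a bounded function $\psi$
on $K_L$, set
\[
\Phi(z,x):=\sup_{p\in K_L}\bigl\{p\cdot x+G(p)\cdot z-\psi(p)\bigr\},
\qquad z\in\R^m,\ x\in\R^d .
\]
Then, for all $h,r>0$,
\[
\E\int\Phi(B_h,x)\gamma_r(x)\,dx\le\int\Phi(0,x)\gamma_r(x)\,dx
+\frac{h\sqrt d}{2r}\sup_{K_L}|V| .
\]
\end{lemma}

\begin{proof}
For a finite set $P\subset K_L$ and $\beta>0$, put
\[
\Phi_\beta(z,x):=\frac1\beta\log\sum_{p\in P}
\exp\bigl(\beta\,[\,p\cdot x+G(p)\cdot z-\psi(p)\,]\bigr).
\]
This function is smooth, with bounded first and second derivatives. Let
$\langle\cdot\rangle$ be the average over two independent points $p,q\in P$, each
drawn with probabilities proportional to the terms of the sum. It depends on
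$(z,x)$. Differentiating and using \eqref{eq:V}, we obtain
\[
\Delta_z\Phi_\beta
=\frac\beta2\bigl\langle|G(p)-G(q)|^2\bigr\rangle
\le\frac\beta2\bigl\langle(V(p)-V(q))\cdot(p-q)\bigr\rangle
=\operatorname{div}_x\langle V(p)\rangle .
\]
Hence $F(z):=\int\Phi_\beta(z,x)\gamma_r(x)\,dx$ satisfies
\[
\Delta F\le-\int\langle V(p)\rangle\cdot D\gamma_r\,dx
\le\frac{\sqrt d}{r}\sup_{K_L}|V| .
\]
It\^o's formula for $F(B_h)$ gives the claim with $\Phi_\beta$ in place of $\Phi$. As
$\beta\to\infty$, $\Phi_\beta$ converges uniformly to the maximum over $P$. Finally,
let $P$ increase to a countable set over which the points $(p,\psi(p))$ are dense in
the graph of $\psi$. The maxima increase to $\Phi$, and monotone convergence applies.
\end{proof}

\begin{proposition}
\label{prop:upper}
For every continuous $G$,
\[
\E\bigl[J^L(G,B)\bigr]\le\sqrt{2dL}\;[G]_L,\qquad
\E\bigl[\Lambda^L(G,B)\bigr]\le C_{d,m,L}\,\|G\|_L .
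\]
\end{proposition}

\begin{proof}
Let $V$ be bounded and satisfy \eqref{eq:V}, and let $\pi$ be a dyadic partition of
$[0,1]$. The increment $\xi_n$ is independent of $\psi_{n-1}$. By \eqref{eq:phi} and
Lemma~\ref{lem:onestep},
\[
\E\int\phi_n\gamma_r\,dx\le\E\int\phi_{n-1}\gamma_r\,dx
+\frac{(t_n-t_{n-1})\sqrt d}{2r}\sup_{K_L}|V| .
\]
Since $\phi_N$ is convex, $\phi_N(0)\le\int\phi_N\gamma_r\,dx$. Summing over $n$ and
recalling that $\phi_0=L|\cdot|$, we get
\[
\E\bigl[J^L_\pi(G,B)\bigr]\le Lr\sqrt d+\frac{\sqrt d}{2r}\sup_{K_L}|V| .
\]
Along dyadic partitions, $J^L_\pi$ increases to $J^L$. Optimising in $r$ and $V$
gives the first bound. The second follows from Lemma~\ref{lem:Lambda}(ii).
\end{proof}

\subsection{Lower bound}

\begin{proposition}
\label{prop:lower}
Let $H$ be continuous and assume that $A:=\E[\Lambda^{L+3}(H,B)^2]$ is finite. Then
\[
\sup_{K_L}|H|^2\le A,\qquad [H]_L^2\le(4L+12)A .
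\]
\end{proposition}

\begin{proof}
Write $\Lambda=\Lambda^{L+3}(H,B)$. The two-point sequence $(0,1)$ shows that
$|H(p)\cdot B_1|\le\Lambda$ for $p\in K_L$. Squaring and taking expectations gives the
first bound.
\smallskip

\noindent\textit{First Step.} Let $G=H*\varrho_\varepsilon$. By
Lemma~\ref{lem:Lambda}(iv), $\Lambda^{L+2}(G,B)\le\Lambda$. We run the scheme for $G$
on $K_{L+2}$, with $t_n=n/N$, and split each step into a free move and a reflection:
\[
y_n:=\psi_{n-1}-G\cdot\xi_n,\qquad r_n:=y_n-\psi_n\ge0 .
\]
Thus $\psi_n=-G\cdot B_{t_n}-\sum_{j\le n}r_j$. By definition of $\Lambda^{L+2}$, we
have $\psi_n\ge-\Lambda$ and $|G\cdot B_{t_n}|\le\Lambda$ on $K_{L+2}$. In particular
$|\psi_n|\le\Lambda$. As $\psi_n$ is convex, it follows that, on the interior $O$ of
$K_{L+1}$,
\begin{equation}
\label{eq:apriori}
\sum_{n=1}^Nr_n\le2\Lambda,\qquad|D\psi_n|\le2\Lambda\quad\text{a.e.}
\end{equation}

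\noindent\textit{Second Step.} Let $\kappa$ bound the first and second derivatives of
$G$ on $K_{L+2}$, in operator norm. Fix a unit vector $e$. Since $\psi_n=y_n-r_n$,
\[
(\partial_ey_n)^2\le(\partial_e\psi_n)^2+2\,\partial_ey_n\,\partial_er_n
\qquad\text{a.e. on } O .
\]
The function $r_n$ is Lipschitz and non-negative on $O$. By convexity of
$\psi_{n-1}$, the measure $\partial_e^2y_n$ is bounded below by $-\kappa|\xi_n|$. In
the sense of distributions on $O$, we therefore have
\[
\partial_ey_n\,\partial_er_n
=\partial_e(r_n\,\partial_ey_n)-r_n\,\partial_e^2y_n
\le\partial_e(r_n\,\partial_ey_n)+\kappa|\xi_n|\,r_n .
\]
This bounds the contribution of the reflection by an exact derivative and a small
error. On the other hand, $\xi_n$ is centred and independent of $\psi_{n-1}$, so
\[
\E\bigl[(\partial_ey_n)^2\bigr]
=\E\bigl[(\partial_e\psi_{n-1})^2\bigr]+\frac1N|\partial_eG|^2 .
\]
We combine the last three displays, take expectations and sum over $n$. Set
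\[
U:=\E\Bigl[\sum_{n=1}^Nr_n\,Dy_n\Bigr],\qquad
b_N:=2\kappa\,\E\Bigl[\Lambda\max_{n\le N}|\xi_n|\Bigr].
\]
Neither depends on $e$. By \eqref{eq:apriori},
\[
|\partial_eG|^2\le4A+2b_N+2\,\partial_e(e\cdot U),\qquad|U|\le4A+b_N
\qquad\text{on } O .
\]
By the Cauchy--Schwarz inequality, $b_N\to0$. Choose $N$ so that
$(2L+4)b_N\le\varepsilon$, and define $V(p):=2U(p)+(4A+2b_N)p$. For every unit vector
$e$,
\begin{equation}
\label{eq:infinitesimal}
|\partial_eG|^2\le\partial_e(e\cdot V),\qquad|V|\le(4L+12)A+\varepsilon
\qquad\text{on } O .
\end{equation}

\noindent\textit{Third Step.} Put $G_\varepsilon=G*\varrho_\varepsilon$ and
$V_\varepsilon=V*\varrho_\varepsilon$. By Jensen's inequality, these smooth functions
satisfy \eqref{eq:infinitesimal} pointwise on $K_L$. For $p\ne q$ in $K_L$, take
$e=(p-q)/|p-q|$ and integrate along the segment $[q,p]$:
\[
|G_\varepsilon(p)-G_\varepsilon(q)|^2
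\le|p-q|\int_{[q,p]}|\partial_eG_\varepsilon|^2
\le\bigl(V_\varepsilon(p)-V_\varepsilon(q)\bigr)\cdot(p-q).
\]
As $\varepsilon\to0$, $G_\varepsilon$ converges uniformly to $H$ on $K_L$. By
Tychonoff's theorem, the fields $V_\varepsilon$ have a cluster point for pointwise
convergence. It is bounded by $(4L+12)A$ and satisfies \eqref{eq:V} with $H$ in place
of $G$.
\end{proof}

\section{Passage to the limit}
\label{se:4}

We need two properties of Wiener measure, see \cite[Chapter~2]{Bogachev}. A Borel set
that is invariant under all Cameron--Martin translations has probability $0$ or $1$.
A measurable seminorm that is almost surely finite has moments of all orders
(Fernique's theorem).

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
\textit{First Step.} Let $H\in\cH$ and let $L$ be an integer. By
Proposition~\ref{prop:upper} and Fernique's theorem, $\E[\Lambda^L(H,B)^4]<\infty$. Let
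$\omega_L(\delta)$ be the supremum of $\Lambda^L_I(H,B)$ over intervals of length at
most $\delta$. For $n\ge2$, every interval of length at most $1/n$ lies in one of the
intervals $[(j-1)/n,(j+1)/n]$, $1\le j<n$. Brownian scaling gives
\[
\E\bigl[\omega_L(1/n)^4\bigr]\le n\,(2/n)^2\,\E\bigl[\Lambda^L(H,B)^4\bigr]
\longrightarrow0 .
\]
As $\omega_L$ is monotone, $\omega_L(0+)=0$ almost surely, for all integers $L$. If
$u_0$ is $L$-Lipschitz, then $u^{H,\zeta_k}$ is $L$-Lipschitz in space. By
\eqref{eq:dt} and Lemma~\ref{lem:Lambda}(iii),
\[
\|u^{H,\zeta_k}(t,\cdot)-u^{H,\zeta_k}(s,\cdot)\|_\infty
\le|\nu_k|\,\omega_L\bigl(|t-s|+2\delta_k\bigr).
\]
Since $\delta_k\to0$ and each $u^{H,\zeta_k}$ is uniformly continuous, the sequence is
uniformly equicontinuous. A uniformly continuous $u_0$ is a uniform limit of
Lipschitz functions, so (i) follows from \textbf{V.1}.
\smallskip

\noindent\textit{Second Step.} Assume that $\|H\|_L=\infty$. By sublinearity and
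\eqref{eq:BV}, the event $\{J^{L+3}(H,B)<\infty\}$ is invariant under Cameron--Martin
translations. Suppose that it has probability one. By symmetry of $B$,
$J^{L+3}(-H,B)$ is also almost surely finite, and so is $\Lambda^{L+3}(H,B)$ by
Lemma~\ref{lem:Lambda}(ii). Fernique's theorem and Proposition~\ref{prop:lower} then
give $\|H\|_L<\infty$, a contradiction.

Hence $J^{L+3}(H,B)=\infty$ almost surely. By scaling,
$J^{L+3}_{[0,t]}(H,B)=\infty$ almost surely for $t=1/j$, $j\ge1$. This extends to all
$t\in(0,1]$, because appending one point to a partition changes $J_\pi$ by a bounded
amount. If $\zeta_k\to B$ uniformly, then \eqref{eq:cone} and lower semicontinuity
give $u^{H,\zeta_k}(t,0)\to\infty$. The solutions are $(L+3)$-Lipschitz in space, which
proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{First Step.} Let $H\in\cH_0$. For each integer $L$, choose $G_j\in C^2$ with
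$\sum_j\|H-G_j\|_L<\infty$. By Proposition~\ref{prop:upper}, almost surely,
$\Lambda^L(H-G_j,B)\to0$. Fix a trajectory for which this holds for every $L$. Let
$u_0$ be $L$-Lipschitz and let $(\zeta_k)$ be admissible. By \eqref{eq:dzeta} and
Lemma~\ref{lem:Lambda}(iii) and (v),
\[
\|u^{H,\zeta_k}-u^{H,\zeta_l}\|_\infty
\le\bigl(|\nu_k|+|\nu_l|\bigr)\,\Lambda^L(H-G_j,B)
+2C_{G_j,L}\|\zeta_k-\zeta_l\|_\infty .
\]
Conditions \textbf{A.1} and \textbf{A.2} imply that $\zeta_k\to B$ uniformly. Letting
$k,l\to\infty$ and then $j\to\infty$, we see that the solutions form a Cauchy
sequence. By \textbf{V.1}, the same is true for uniformly continuous $u_0$. So
\eqref{eq:HJ} is well posed.

Passing to the limit in \eqref{eq:dH} along $(B^k)$, for which $|\nu_k|=1$, gives
$\|u^H-u^{\widetilde H}\|_\infty\le\Lambda^L(H-\widetilde H,B)$. Now
\eqref{eq:stability} follows from Proposition~\ref{prop:upper}.
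\smallskip

\noindent\textit{Second Step.} Conversely, assume that \eqref{eq:HJ} is well posed.
Then $H\in\cH$ by Theorem~\ref{thm:dichotomy}(ii). Fix $L>4$. The variable
$\Lambda:=\Lambda^L(H,B)$ is square integrable. We claim that, almost surely,
\begin{equation}
\label{eq:tail}
\lim_{k\to\infty}\Lambda^L(H,B-B^k)=0 .
\end{equation}
Fix a trajectory for which $\Lambda<\infty$ and all admissible sequences yield
convergent solutions. By \eqref{eq:cone}, $J^L(H,\zeta_k)$ has the same limit for all
admissible sequences. Taking $\zeta_k=B^k$ shows that this limit is at most $\Lambda$.

Let $c\in\R$ and let $n_k\ge k$ be arbitrary integers. The sequence
$\zeta_k=B^k+c\,(B^{n_k}-B^k)$ is admissible. By sublinearity,
\[
\limsup_{k\to\infty}J^L\bigl(H,c\,(B^{n_k}-B^k)\bigr)
\le\limsup_{k\to\infty}\bigl[J^L(H,\zeta_k)+\Lambda^L(H,B^k)\bigr]\le2\Lambda .
\]
Divide by $|c|$ and let $c\to\pm\infty$. This gives
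$\limsup_kJ^L(\pm H,B^{n_k}-B^k)\le0$, and Lemma~\ref{lem:Lambda}(ii) yields
$\Lambda^L(H,B^{n_k}-B^k)\to0$. Since $(n_k)$ is arbitrary,
$\sup_{n\ge k}\Lambda^L(H,B^n-B^k)\to0$. Lower semicontinuity proves \eqref{eq:tail}.
\smallskip

\noindent\textit{Third Step.} Let $H_\varepsilon=H*\varrho_\varepsilon$. By
Lemma~\ref{lem:Lambda}(iv) and \eqref{eq:BV},
\[
\Lambda^{L-1}(H-H_\varepsilon,B)\le2\Lambda^L(H,B-B^k)
+\sup_{K_L}|H-H_\varepsilon|\int_0^1|\dot B^k(t)|\,dt .
\]
Let $\varepsilon\to0$ and then $k\to\infty$. By \eqref{eq:tail}, the left-hand side
tends to $0$ almost surely. It is bounded by $2\Lambda$, so it also tends to $0$ in
$L^2$. Proposition~\ref{prop:lower} gives $\|H-H_\varepsilon\|_{L-4}\to0$. As $L$ is
arbitrary, $H\in\cH_0$.
\end{proof}

\section{Hamiltonians with one derivative}
\label{se:5}

This section proves Corollary~\ref{cor}.

\subsection{Computation of the seminorms}

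If $G$ is $\ell$-Lipschitz on $K_L$, then $V(p)=\ell^2p$ satisfies \eqref{eq:V}, so
$[G]_L\le\ell\sqrt L$. Hence locally Lipschitz functions belong to $\cH$. Applying the
bound to $G=H-H*\varrho_\varepsilon$ shows that $C^1\subset\cH_0$, which proves (i).

Suppose that $G$ satisfies \eqref{eq:V}. For a unit vector $e$ and
$-L\le a_0<\dots<a_n\le L$, a telescoping sum gives
\[
\sum_{j=1}^n\frac{|G(a_je)-G(a_{j-1}e)|^2}{a_j-a_{j-1}}\le2\sup_{K_L}|V| .
\]
The linear interpolations of $a\mapsto G(ae)$ are thus bounded in $W^{1,2}(-L,L)$, so
this function belongs to $W^{1,2}(-L,L)$. Therefore, if one of the conditions in (ii)
fails, then $H\notin\cH$ and Theorem~\ref{thm:dichotomy}(ii) applies.

Conversely, let $d=1$ and $G\in W^{1,2}(-L,L)$. By the Cauchy--Schwarz inequality,
$V(p)=\int_{-L}^p|G'|^2$ satisfies \eqref{eq:V}. So $[G]_L\le\|G'\|_{L^2(-L,L)}$, and
the density of smooth functions gives $W^{1,2}_{\rm loc}\subset\cH_0$.

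If $G(p)=g(|p|)$, put $v(a)=\int_0^a|g'|^2$ and $V(p)=v(|p|)\,p/|p|$, with $V(0)=0$.
Then
\[
\bigl(V(p)-V(q)\bigr)\cdot(p-q)\ge\bigl(v(|p|)-v(|q|)\bigr)\bigl(|p|-|q|\bigr)
\ge|G(p)-G(q)|^2 ,
\]
so $[G]_L\le\|g'\|_{L^2(0,L)}$. Smooth profiles that are constant near $0$ are dense
in $W^{1,2}(0,L)$, and they define smooth radial functions. This completes the proof
of (ii).

\subsection{A Lipschitz counterexample}

We start with $d=3$ and $m=1$. Set
\[
M=\frac1{100},\qquad N_k=4^{k^2},\qquad\lambda_k=\frac1{20\sqrt{N_k}},\qquad k\ge1 .
\]
Let $\alpha_k(q)$ be the distance from $q$ to $\R\setminus(2\lambda_{k+1},2\lambda_k)$,
and let $\vartheta(y)=\max(-M,\min(M,y))$. Define
\begin{align*}
H(p)&=\sum_{k\text{ even}}\alpha_k(p_2)\sin(p_1/\lambda_k)
+\sum_{k\text{ odd}}\alpha_k(p_2)\sin(p_3/\lambda_k),\\
u_0(x)&=|x_1|+\vartheta(x_2)-|x_3| .
\end{align*}
The $\alpha_k$ are $1$-Lipschitz, bounded by $\lambda_k$, and positive on disjoint
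intervals. Hence $H$ is Lipschitz. The even terms push the step $\vartheta$ to the
left and the odd terms push it to the right. We show that, with $N_k$ time steps, the
$k$-th term prevails.
\smallskip

\noindent\textit{First Step.} Fix an even $k$, and write $N=N_k$, $\lambda=\lambda_k$
and $t_n=n/N$. Let $\zeta=B^{2k^2}$ be the interpolation of $B$ at these times. Put
$u_k=u^{H,\zeta}$ and $s(t)=\int_0^t|\dot\zeta|$. The Hamiltonian vanishes on
$\{p_2=0\}$, and
\begin{equation}
\label{eq:window}
\bigl|H(p)-p_2\sin(p_1/\lambda)\bigr|\le3\lambda_{k+1}
\qquad\text{if } 0\le p_2\le\lambda .
\end{equation}
Indeed, $H(p)=(p_2-2\lambda_{k+1})\sin(p_1/\lambda)$ for
$p_2\in[2\lambda_{k+1},\lambda]$, and $|H(p)|\le\lambda_{k+1}$ for
$p_2\in[0,2\lambda_{k+1}]$. Set
\[
w(t,x):=\vartheta\bigl(\lambda(x_2+s(t))-2M\bigr)-|x_3|-3\lambda_{k+1}s(t).
\]
We claim that, for all $n\le N$, $|a|\le1$ and $x\in\R^3$,
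\begin{equation}
\label{eq:barrier}
u_k(t_n,x)\ge ax_1-8Ma^2+w(t_n,x)-8\pi^2M\lambda^2n .
\end{equation}
If $|a|\ge1/2$, the right-hand side is at most $ax_1-M-|x_3|$. This is a stationary
solution lying below $u_0$, so \eqref{eq:barrier} holds. If $n=0$,
\eqref{eq:barrier} follows from $\vartheta(y)\ge\vartheta(\lambda y-2M)$.

Assume \eqref{eq:barrier} at some $n<N$. Call $a$ \emph{good} if
$\sin(a/\lambda)\dot\zeta=|\dot\zeta|$ on $(t_n,t_{n+1})$. For good $a$, the function
$ax_1+w(t,x)$ is a subsolution on this interval. To check this, note that a test
function touching it from above has a spatial gradient $p$ with $p_1=a$ and
$p_2\in[0,\lambda]$, and has time derivative $(p_2-3\lambda_{k+1})|\dot\zeta|$. By
\eqref{eq:window}, the latter is at most $H(p)\dot\zeta$. Comparison gives, for good
$a\in[-1,1]$,
\[
u_k(t_{n+1},x)\ge ax_1-8Ma^2+w(t_{n+1},x)-8\pi^2M\lambda^2n .
\]
Every $a\in[-1/2,1/2]$ is a convex combination of two good values at distance
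$2\pi\lambda<1/2$ from each other. The same combination of their squares exceeds
$a^2$ by at most $\pi^2\lambda^2$. Averaging the two corresponding inequalities proves
\eqref{eq:barrier} at $n+1$.
\smallskip

\noindent\textit{Second Step.} The variable $s(1)/\sqrt{N_k}$ has mean $\sqrt{2/\pi}$
and variance at most $1/N_k$, which is summable. Therefore, almost surely,
\[
\lambda_ks(1)\to\frac1{20}\sqrt{\frac2\pi}>3M,\qquad\lambda_{k+1}s(1)\to0 .
\]
Also $8\pi^2\lambda^2N=\pi^2/50<1/2$. Taking $a=0$ and $n=N$ in \eqref{eq:barrier}, we
obtain, almost surely,
\begin{equation}
\label{eq:even}
\liminf_{k\to\infty,\ k\text{ even}}u_k\bigl(1,(0,x_2,0)\bigr)\ge\frac M2,
\qquad x_2\in\R .
\end{equation}
The function $-u_k(t,(x_3,-x_2,x_1))$ has the same initial condition as $u_k$. It
solves the equation whose Hamiltonian is obtained from $H$ by exchanging the roles of
even and odd indices. The same argument thus gives $\limsup u_k(1,0)\le-M/2$ along odd
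$k$. This proves \eqref{eq:oscillation} for $d=3$, and for $d>3$ after adding dummy
variables.
\smallskip

\noindent\textit{Third Step.} For $d=2$, delete the variable $x_3$ and the odd terms
of $H$. The proof of \eqref{eq:even} is unchanged. On the other hand, $u_0$ coincides
on $\{x_2\le-M\}$ with the stationary solution $|x_1|-M$. Since $H$ is Lipschitz,
equation \eqref{eq:HJzeta} has a finite speed of propagation for each fixed $k$
\cite{CL}. Hence $u_k(1,(0,x_2))=-M$ when $x_2$ is sufficiently negative, depending on
$k$. Together with \eqref{eq:even}, this rules out uniform convergence. So
\eqref{eq:HJ} is not well posed, and Corollary~\ref{cor} is proved. \qed

\begin{thebibliography}{99}
\footnotesize

\bibitem{BE}
M.~Bardi and L.\,C.~Evans.
On Hopf's formulas for solutions of Hamilton--Jacobi equations.
\emph{Nonlinear Anal.} 8 (1984), 1373--1381.

\bibitem{Bogachev}
V.\,I.~Bogachev.
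\emph{Gaussian Measures}.
American Mathematical Society, 1998.

\bibitem{Brenier}
Y.~Brenier.
$L^2$ formulation of multidimensional scalar conservation laws.
\emph{Arch. Ration. Mech. Anal.} 193 (2009), 1--19.

\bibitem{BG}
Y.~Brenier and E.~Grenier.
Sticky particles and scalar conservation laws.
\emph{SIAM J. Numer. Anal.} 35 (1998), 2317--2328.

\bibitem{Chatterjee}
S.~Chatterjee.
An error bound in the Sudakov--Fernique inequality.
arXiv preprint, 2005.

\bibitem{CIL}
M.\,G.~Crandall, H.~Ishii and P.-L.~Lions.
Uniqueness of viscosity solutions of Hamilton--Jacobi equations revisited.
\emph{J. Math. Soc. Japan} 39 (1987), 581--596.

\bibitem{CL}
M.\,G.~Crandall and P.-L.~Lions.
Viscosity solutions of Hamilton--Jacobi equations.
\emph{Trans. Amer. Math. Soc.} 277 (1983), 1--42.

\bibitem{DH}
F.~Delarue and W.\,R.\,P.~Hammersley.
Rearranged Stochastic Heat Equation.
arXiv:2210.01239.

\bibitem{DHito}
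F.~Delarue and W.\,R.\,P.~Hammersley.
It\^o's Formula for the Rearranged Stochastic Heat Equation.
arXiv preprint, June 2024.

\bibitem{DS}
T.-C.~Dinh and N.~Sibony.
Decay of correlations and the central limit theorem for meromorphic maps.
\emph{Comm. Pure Appl. Math.} 59 (2006), 754--768.

\bibitem{Gassiat}
P.~Gassiat.
A stochastic Hamilton--Jacobi equation with infinite speed of propagation.
\emph{C. R. Math. Acad. Sci. Paris} 355 (2017), 296--298.

\bibitem{GG}
P.~Gassiat and B.~Gess.
Regularization by noise for stochastic Hamilton--Jacobi equations.
\emph{Probab. Theory Related Fields} 173 (2019), 1063--1098.

\bibitem{LSS}
P.-L.~Lions, B.~Seeger and P.\,E.~Souganidis.
Interpolation results for pathwise Hamilton--Jacobi equations.
\emph{Indiana Univ. Math. J.} 71 (2022).

\bibitem{LS1}
P.-L.~Lions and P.\,E.~Souganidis.
Fully nonlinear stochastic partial differential equations.
\emph{C. R. Acad. Sci. Paris S\'er. I Math.} 326 (1998), 1085--1092.

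\bibitem{LS2}
P.-L.~Lions and P.\,E.~Souganidis.
Fully nonlinear stochastic partial differential equations: non-smooth equations and
applications.
\emph{C. R. Acad. Sci. Paris S\'er. I Math.} 327 (1998), 735--741.

\bibitem{Souganidis}
P.\,E.~Souganidis.
Pathwise solutions for fully nonlinear first- and second-order partial differential
equations with multiplicative rough time dependence.
In \emph{Singular Random Dynamics}, Lecture Notes in Math. 2253, Springer, 2019.

\end{thebibliography}

\end{document}
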